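\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\KK{\mathbb K}
\newcommand\DD{\mathbb D}
\newcommand\HH{\mathbb H}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\fa{\mathfrak a}
\newcommand\fm{\mathfrak m}
\newcommand\Spinc{\mathrm{Spin}^c}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Exotic conjugate surfaces and cyclotomic anti-Zariski tuples}
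\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J80, 14H50, 14F45, 14G32, 57K40}
\keywords{Conjugate varieties, exotic smooth structures, Zariski pairs}

\begin{document}

\begin{abstract}
For every number field we construct a smooth projective surface whose conjugates are all homeomorphic, while two of them are diffeomorphic only if they come from the same infinite place. Hence every element of $\Gal(\overline\QQ/\QQ)$ other than the identity and complex conjugation changes the smooth structure of some surface without changing its topology. We also answer, for $d\geq7$, a question of Artal, Cogolludo and Mart\'in-Morales on plane curves of degree $2d$ with three cusps of type $(d,d+1)$. All these curves have homeomorphic embeddings, but their complements form $\lfloor d/2\rfloor+1$ diffeomorphism types.
\end{abstract}
\maketitle

\section*{Introduction}

A variety $V$ over a number field $\KK$ yields a complex variety $V^\sigma$ for each embedding $\sigma:\KK\to\CC$. These are the \emph{conjugates} of $V$. Serre~\cite{Se64} discovered that they need not be homeomorphic, and Abelson~\cite{Ab} showed that this can happen when their fundamental groups agree. Later work asked how much of $\Gal(\overline\QQ/\QQ)$ is visible in this way. Easton and Vakil~\cite{EV} proved that it acts faithfully on the irreducible components of the moduli space of surfaces of general type. Bauer, Catanese and Grunewald~\cite{BCG}, and Gonz\'alez-Diez and Jaikin-Zapirain~\cite{GJ}, proved the same for connected components, using surfaces whose conjugates have different fundamental groups.

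In this paper we show that smooth structures alone see the whole Galois group. For every $\KK$ we construct a smooth projective surface $S$ over $\KK$ such that all the $S^\sigma$ are homeomorphic, and $S^\sigma$ is diffeomorphic to $S^\tau$ only if $\tau=\sigma$ or $\tau=\bar\sigma$ (Theorem~\ref{thm:surfaces}). This is optimal, since complex conjugation is always a diffeomorphism.

Our starting point is the work of Artal, Cogolludo and Mart\'in-Morales~\cite{ACM} on the family $\Sigma^{(d)}$ of irreducible plane curves of degree $2d$ with three singular points of type $u^d+v^{d+1}$. Its components are indexed by the $d$-th roots of unity $\zeta$ up to inversion. If the three lines through pairs of singular points are added to the curve, then $\zeta^{\pm1}$ becomes a topological invariant, both of the embedding~\cite{Sh} and of the complement~\cite{ACM}. Question~4.1 of~\cite{ACM} asks what happens without the lines. We prove that for $d\geq7$ all the curves in $\Sigma^{(d)}$ have homeomorphic embeddings, whereas the smooth structure of the open complement determines $\zeta^{\pm1}$ (Theorem~\ref{thm:curves}). This also answers a question of Ren and Shustin~\cite{RS}. They asked for topologically equivalent irreducible curves in components which are neither equal nor complex conjugate, and listed $\Sigma^{(d)}$ among the candidates. Exotic knottings of algebraic curves by smooth surfaces are due to Finashin~\cite{Fi}, and exotic pairs of analytic curves in $\CC^2$ to Hayden~\cite{Ha}.

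In both results the homeomorphisms come from Kreck's stable classification~\cite{Kr}, followed by cancellation in the manner of Hambleton and Kreck~\cite{HK}. Each case has its own difficulty. The fundamental groups of our surfaces contain non-abelian free groups, so the difference between two conjugates must first be confined to a piece with finite fundamental group. The complement of a plane curve has zero intersection form, so it has no summand $S^2\times S^2$, and a different cancellation criterion is needed. The surfaces are distinguished by the canonical class modulo $3$. The divisibility of the canonical class has been used as a smooth invariant since~\cite{FMM}, and its torsion was used in~\cite{ADK} to distinguish branched covers.

The paper is organized as follows. The surfaces are constructed in \S\ref{sec:construction}, the cancellation criterion is proved in \S\ref{sec:cancellation}, and the conjugate surfaces are compared in \S\ref{sec:surfaces}. The curves of $\Sigma^{(d)}$ are treated in \S\ref{sec:curves}. We close in \S\ref{sec:questions} with what remains open, including the cases $d=4,5,6$.

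\section{Construction of a family of conjugate surfaces}\label{sec:construction}

Fix a number field $\KK$ and regard $\overline\QQ$ as a subfield of $\CC$. A finite group scheme over $\QQ$ is viewed as a finite group with an action of $\Gal(\overline\QQ/\QQ)$. We build one surface over $\QQ$, and obtain the conjugates as its quotients by several free actions of the same group.

\subsection{The group $\Gamma$ and the characters $\alpha_\sigma$}

Choose an elliptic curve $E$ over $\KK$ whose $j$-invariant generates $\KK$, so that the curves $E^\sigma$ are pairwise non-isomorphic. By~\cite{Be} there is a finite $\KK$-morphism $E\to\PP^1$ unramified outside $\{0,1,\infty\}$. We regard it as a covering of $\PP^1_\QQ$, which over $\CC$ is the disjoint union of the $E^\sigma$. Its fiber over $\frac12$ is a finite set $\Omega=\bigsqcup_\sigma\Omega_\sigma$, and the Galois group permutes the $\Omega_\sigma$ as it permutes the embeddings.

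Take two distinct primes $p_0,p_1>\max(|\Omega|,3)$. Let $G$ be the geometric monodromy group of the disjoint union of $E$ and the coverings $y^{p_0}=x$ and $y^{p_1}=1-x$. Let $\beta:Z\to\PP^1$ be the corresponding connected $G$-covering. Since the base point is rational, the Galois group acts on $G$ compatibly with its action on $\Omega$. Thus $G$ is a group scheme over $\QQ$, and $Z$ and the action of $G$ on it are defined over $\QQ$. The ramification indices of $\beta$ over $0$, $1$, $\infty$ are divisible, respectively, by $p_0$ but not $p_1$, by $p_1$ but not $p_0$, and by both. So they are pairwise distinct and define a hyperbolic triangle group $\Delta$, with $Z=\HH/\ker(\Delta\to G)$. The $\Delta$-set $\Omega_\sigma$ is the monodromy of $E^\sigma\to\PP^1$.

Let $H$ be the alternating group on four letters, and let $\chi:H\to\mu_3$ be an epimorphism. We let a Galois automorphism act on $H$ trivially if it fixes $\mu_3$, and by conjugation by a fixed transposition otherwise. Then $\chi$ is equivariant. Put
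\[
A:=H^\Omega,\qquad \Gamma:=A\rtimes G,\qquad \Pi:=A\rtimes\Delta.
\]
The group $\Gamma$ is a finite group scheme over $\QQ$. Let $\chi_\omega:A\to\mu_3$ be $\chi$ applied to the factor $\omega\in\Omega$, and define
\[
\alpha_\sigma:\Gamma\to\mu_3,\qquad \alpha_\sigma(a,g):=\prod_{\omega\in\Omega_\sigma}\chi_\omega(a).
\]
The family $(\alpha_\sigma)_\sigma$ is Galois equivariant. In other words, the $\alpha_\sigma$ are the conjugates of a single character of $\Gamma$ defined over $\KK$.

\subsection{The surfaces $S_\alpha$}\label{sec:Salpha}

We start with the Godeaux--Serre construction~\cite{Se58}. Let $\Gamma$ act on the sum of two copies of its regular representation and three trivial representations. This action is defined over $\QQ$ and has trivial determinant. Its dimension $N=2|\Gamma|+3$ is congruent to $3$ modulo $6$, and the action on $\PP^{N-1}$ is free outside a set of codimension at least $3$. Choose a multiple $\delta$ of $6$ such that the invariant forms of degree $\delta$ embed $\PP^{N-1}/\Gamma$. Then $N-3$ general invariant forms of degree $\delta$ cut out a smooth simply connected surface $Y$ on which $\Gamma$ acts freely. Two more such forms $f_0,f_1$ define a pencil $f=f_0/f_1$ on $Y$, with simple base points and smooth members over $0,1,\infty$.

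Next choose a multiple $m$ of $\delta$ so large that the following holds:
\begin{itemize}
\item[$(*)$] some invariant form of degree $3m$ cuts on $Y/\Gamma$ a curve which has $|\Gamma|+1$ singular points of type $u^2+v^7$, is transverse to $\{f_0=0\}$, and avoids the base points.
\end{itemize}
This is possible because high powers of an ample bundle separate any given jets. Let $b$ be a general invariant form of degree $3m$. Its zero curve on $Y$ is smooth, avoids the base points, and is transverse to the members over $0,1,\infty$. All the general choices can be made over $\QQ$. The triple covering
\[
Y':=\{w^3=b\}\longrightarrow Y
\]
is branched along a smooth ample curve, so $Y'$ is smooth and simply connected. The group $\Gamma\times\mu_3$ acts on $Y'$, the second factor multiplying $w$. Let $X$ and $X'$ be the blow-ups of $Y$ and $Y'$ at the base points of $f$, and put
\[
\tilde S:=Z\times_{\PP^1}X'=\{\beta=f\}\subset Z\times Y'.
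\]
The group $\Gamma\times\mu_3$ acts diagonally on $\tilde S$. For any character $\alpha:\Gamma\to\mu_3$, let $\Gamma_\alpha\subset\Gamma\times\mu_3$ be its graph. It acts freely on $Y'$. We set
\[
S_\alpha:=\tilde S/\Gamma_\alpha,\qquad X_\alpha:=X'/\Gamma_\alpha.
\]

\begin{prop}\label{prop:S}
Each $S_\alpha$ is a smooth connected projective surface with ample canonical bundle and fundamental group $\Pi$. There is a surface $S$ over $\KK$ with $S^\sigma=S_{\alpha_\sigma}$ for all $\sigma$.
\end{prop}

\begin{proof}
The maps $\beta$ and $f:X'\to\PP^1$ have no common critical value, so $\tilde S$ is smooth. Thus $S_\alpha$ is a smooth ample divisor in the smooth threefold $(Z\times Y')/\Gamma_\alpha=(\HH\times Y')/\Pi$, and the Lefschetz theorem gives its fundamental group. By adjunction,
\begin{equation}\label{eq:canonical}
K_{\tilde S}=\big(K_Z\otimes\beta^*\cO(1)\big)\boxtimes\cO(k)\big|_{\tilde S},\qquad k:=(N-2)\delta-N+2m\equiv3\pmod 6.
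\end{equation}
This bundle is ample. Finally, $S$ is the quotient of $\tilde S_\KK$ by the graph of the character over $\KK$ whose conjugates are the $\alpha_\sigma$.
\end{proof}

\section{A cancellation criterion}\label{sec:cancellation}

\subsection{Stable diffeomorphisms and transvections}

In this section manifolds are compact, connected, oriented, smooth and of dimension four. We write $W^{(r)}:=W\#r(S^2\times S^2)$.

\begin{thm}[{\cite[\S4]{Kr}}]\label{thm:kreck}
Let $\cB\to BSO$ be a fibration which is injective on $\pi_2$ and bijective on $\pi_i$ for $i\geq3$. Let $W_0,W_1$ have equal Euler characteristics and $\cB$-structures given by $2$-connected maps $W_i\to\cB$. Let $\psi:\partial W_0\to\partial W_1$ be a diffeomorphism compatible with these structures. If $W_0\cup_\psi-W_1$ is zero in $\Omega_4(\cB)$, then $\psi$ extends to a diffeomorphism $W_0^{(r)}\to W_1^{(r)}$ for some $r$.
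\end{thm}

Let $\pi=\pi_1(W)$ be finite. Let $\Lambda=\ZZ[\pi]$, with involution $\bar g=g^{-1}$ and augmentation $\varepsilon$. On $\pi_2(W)=H_2(\tilde W)$ we have the hermitian form $\lambda(x,y)=\sum_g(x\cdot gy)g$, which is linear in $x$. A class $y$ is \emph{even} if $y\cdot y$ is even. In that case $\lambda(y,y)=q+\bar q$ for some $q\in\Lambda$, and every such $q$ represents Wall's self-intersection of $y$. If moreover $\lambda(e,e)=\lambda(e,y)=0$, the \emph{transvection}
\[
T_{e,y,q}(x):=x+\lambda(x,e)y-\lambda(x,y)e-\lambda(x,e)qe
\]
is an isometry. Note that $T_{e,y+ce,q}=T_{e,y,q-c+\bar c}$ for $c\in\Lambda$.

The module $\pi_2(W^{(r)})$ is the orthogonal sum of $\pi_2(W)$ and $r$ hyperbolic planes with bases $e_i,f_i$. We call an isometry \emph{realizable} if it is induced by a diffeomorphism of $W^{(r)}$ which is the identity on the boundary and on $\pi_1$. For $r\geq2$, all transvections $T_{e_i,y,q}$ and $T_{f_i,y,q}$ are realizable~\cite[Theorem~1.5]{CS}. So are all isometries of the integral lattice spanned by the $e_i,f_i$~\cite{Wa}.

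\subsection{The criterion}

Case (a) below is a variant of the cancellation theorems of~\cite{HK,Kh}. We include a proof because we need to control the boundary. Case (b) is designed for complements of curves.

\begin{prop}\label{prop:cancel}
Suppose that $\pi=\pi_1(W_0)$ is finite and that $\psi:\partial W_0\to\partial W_1$ extends to a diffeomorphism $W_0^{(r)}\to W_1^{(r)}$. Assume one of the following conditions on $V:=\pi_2(W_0)$.
\begin{itemize}
\item[(a)] There are $u_1,v_1,\dots,u_s,v_s\in V$, with $s>2|\pi|$, such that $\lambda(u_i,u_j)=\lambda(v_i,v_j)=0$ and $\lambda(v_i,u_j)=\delta_{ij}$.
\item[(b)] The group $\pi=\langle t\rangle$ is cyclic of order $n>1$, $\tilde W_0$ is spin, and the intersection form on $H_2(W_0;\ZZ)$ is zero. There are $u_1,v_1,u_2,v_2\in V$ such that $\lambda(u_i,u_j)=0$ and $\lambda(v_i,u_j)=(1-t)\delta_{ij}$.
\end{itemize}
Then $\psi$ extends to a homeomorphism $W_0\to W_1$.
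\end{prop}

We may assume that $r\geq2$. The main step is algebraic.

\begin{lema}\label{lema:transitive}
Assume {\rm(a)} or {\rm(b)}. Let $M$ be the orthogonal sum of $V$ and one or more of the hyperbolic planes, the first of which has basis $e,f$. Let $x\in M$ satisfy $\lambda(x,x)=0$ and $\lambda(x,z)=1$ for some even $z\in M$. Then there is an isometry of $M$ which takes $x$ to $e$ and whose extension by the identity is realizable.
\end{lema}

\begin{proof}
Let $V'$ be the orthogonal complement of $e,f$ in $M$, and write $x=ae+bf+w$ with $w\in V'$. For even $y\in V'$ we have
\begin{align*}
T_{e,y,q}(x)&=(a-\lambda(w,y)-bq)\,e+b\,f+(w+by),\\
T_{f,y,q}(x)&=a\,e+(b-\lambda(w,y)-aq)\,f+(w+ay).
\end{align*}
We call these \emph{$e$-moves} and \emph{$f$-moves}. It suffices to reach $a=1$, for then $\lambda(w,w)=-b-\bar b$ and $x=T_{f,w,-b}(e)$.

\smallskip\noindent\emph{Case} (a). The equations $\lambda(x,u)=\lambda(z,u)=0$ impose $2|\pi|$ linear conditions on $u\in\bigoplus\ZZ u_i$, so they have a primitive solution $u$. Choose $v\in\bigoplus\ZZ v_i$ with $\lambda(v,u)=1$. Since $T_{e,v,0}T_{f,u,0}(e)=u$, all transvections $T_{u,y,q}$ are realizable. For $c\in\Lambda$ we have $T_{u,cz,q}(x)=x-\bar cu$, so we can arrange that $\lambda(x,v)=1$. An $e$-move with $y\in\Lambda v$ and $q=0$ now gives $a=1$.

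\smallskip\noindent\emph{Case} (b). All classes are even. Put $I=(1-t)\Lambda=\ker\varepsilon$. The form $\varepsilon\circ\lambda$ on $V$ is induced from $H_2(W_0;\ZZ)$, so $\lambda(V,V)\subset I$. Applying $\varepsilon$ to the hyperbolic coordinates of $x$ therefore gives a primitive isotropic integral vector. All such vectors are equivalent under integral isometries, so we may assume that
\begin{equation}\label{eq:normal}
a-1\in I,\qquad b\in I,\qquad\lambda(w,V')\subset I.
\end{equation}
These conditions are preserved by all $e$-moves. They are also preserved by $f$-moves with $y\in V$, since then $\varepsilon(q)=0$. We use no other moves.

The ring $R=\Lambda/(1+t+\dots+t^{n-1})$ has dimension one, and multiplication by $1-t$ identifies it with $I$. Define $\ell=(\ell_1,\ell_2):V'\to R^2$ by $\lambda(y,u_i)=(1-t)\ell_i(y)$. Then $\ell(v_1),\ell(v_2)$ is the standard basis. From now on ideals are taken in $R$. We use two operations.

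\smallskip
(P) \emph{Given an ideal $\fa$ and $c\in\{a,b\}$, we can arrange that every prime containing $\ell_1(w)$ and $\ell_2(w)$ contains $c\fa$.}

Take $y=s_1v_1+s_2v_2$, where the $s_i$ map into $\fa$. Use an $f$-move if $c=a$ and an $e$-move if $c=b$. This fixes $c$ and adds $c(s_1,s_2)$ to $\ell(w)$. By prime avoidance, choose $s_1$ so that the new $\ell_1(w)$ lies in no minimal prime which does not contain $c\fa$. Then only finitely many primes contain $\ell_1(w)$ but not $c\fa$, and they are maximal. Choose $s_2$ so that the new $\ell_2(w)$ avoids them.

\smallskip
(Q) \emph{Given a finite set $\mathcal P$ of maximal ideals, there is an $e$-move after which, for all $\fm\in\mathcal P$, we have $\ell(w)\not\equiv0\bmod\fm$ if $b\notin\fm$, and $a\notin\fm$ if $b\in\fm$.}

If $b\notin\fm$, the values of $y$ to be avoided form an affine subspace of codimension two in $V'\otimes R/\fm$. If $b\in\fm$, they satisfy $\lambda(w,y)\equiv a\bmod\fm$. Since $a$, $b$ and $\lambda(w,V')$ generate the unit ideal, this defines an affine hyperplane or the empty set in $V'\otimes R/\bar\fm$. Thus at most $\frac14+\frac12$ of each of these finite vector spaces is excluded, and the Chinese remainder theorem provides $y$.

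\smallskip
Observe that $f$-moves preserve the ideal $(a,\ell(w))$, and $e$-moves preserve the ideal $(b,\ell(w))$. First apply (Q) to a set containing a maximal ideal above each minimal prime. Then no minimal prime contains $(a,\ell(w))$. After applying (P) with $c=a$ and $\fa=R$, no minimal prime contains $\ell(w)$.

Hence there is a finite set $\mathcal P$ of maximal ideals, stable under the involution, which includes all the primes containing $(b,\ell(w))$. Apply (Q) to $\mathcal P$, and then (P) with $c=b$ and $\fa=\bigcap_{\fm\in\mathcal P}\fm$. The second move does not affect the conclusion of (Q). A prime containing $\ell(w)$ now contains $b$ or $\fa$. So it lies in $\mathcal P$, and by (Q) it does not contain $a$. Therefore $(a,\ell(w))=R$.

One more application of (P), with $c=a$ and $\fa=R$, gives $(\ell_1(w),\ell_2(w))=R$. By~\eqref{eq:normal} there is then $y\in\Lambda u_1+\Lambda u_2$ with $\lambda(w,y)=a-1$. The $e$-move with this $y$ and $q=0$ gives $a=1$.
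\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
Let $x_i,z_i\in\pi_2(W_0^{(r)})$ correspond to the standard hyperbolic bases of $W_1^{(r)}$. By Lemma~\ref{lema:transitive} we can change the diffeomorphism in the interior so that $x_1=e_1$. For $i\geq2$ the classes $x_i,z_i$ are then orthogonal to $e_1$. So their projections to the orthogonal complement of $e_1,f_1$ still form hyperbolic bases. Repeating the argument, we reach $x_i\in e_i+\sum_{j<i}\Lambda e_j$ for all $i$.

Attach to $W_0\times[0,1]$ trivial $2$-handles with belt spheres $f_j$, and then $3$-handles along the spheres $x_i$. This gives a cobordism from $W_0$ to $W_1$ relative to $\psi$, and both inclusions are isomorphisms on $\pi_1$. Its relative chain complex is given by the unitriangular matrix $(\lambda(x_i,f_j))$, so it is an $s$-cobordism. Since $\pi$ is finite, it is a topological product~\cite[Theorem~7.1A]{FQ}.
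\end{proof}

\section{Exotic tuples of conjugate surfaces}\label{sec:surfaces}

\subsection{The homeomorphism type}

We return to the notation of \S\ref{sec:construction}. Choose a closed disk $\DD\subset\PP^1$ which contains $0,1,\infty$ in its interior and contains no critical value of $f:X'\to\PP^1$. Let $\DD'$ be the complementary closed disk. Let $\Phi'$, $\Phi_\alpha$, $\Phi$ be the fibers over $0$ of $X'$, $X_\alpha$, $X/\Gamma$. They are connected. Let $W'$, $W_\alpha$, $W$ be the parts of these surfaces over $\DD'$. We fix a $(\Gamma\times\mu_3)$-equivariant smooth trivialization of $X'$ over $\DD$. It gives
\[
X_\alpha=(\DD\times\Phi_\alpha)\cup W_\alpha.
\]

\begin{lema}\label{lema:W}
The manifold $W_\alpha$ has fundamental group $\Gamma$, and its universal covering $W'$ is not spin. Its signature and Euler characteristic do not depend on $\alpha$. It contains $|\Gamma|+1$ disjoint copies of the Milnor fiber of $u^2+v^7+w^3$.
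\end{lema}

\begin{proof}
The surface $X'$ is simply connected, and an exceptional curve $E_0$ of $X'\to Y'$ meets $\Phi'$ once. So $W'$ is simply connected.

Let $h$ be the hyperplane class. By the Lefschetz theorem $Y$ has a homology class of degree one. Its transfer $y\in H_2(Y')$ has $h\cdot y=3$. As $K_{Y'}=(k-\delta)h$ with $k-\delta$ odd, $y\cdot y$ is odd. The class $y-3\delta E_0$ also has odd square, and it is orthogonal to $\Phi'$, so it comes from $W'$.

The signature and Euler characteristic of $W_\alpha$ are determined by those of $X_\alpha$ and $\Phi_\alpha$, which are free quotients of $X'$ and $\Phi'$ by a group of order $|\Gamma|$.

Finally, let $b$ vary among the invariant forms whose zero curve is smooth, transverse to $\{f_0=0\}$ and disjoint from the base points. This set is connected, so the diffeomorphism type of $(X_\alpha,\Phi_\alpha)$ does not change. Taking $b$ close to the form in $(*)$ exhibits the Milnor fibers.
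\end{proof}

\begin{prop}\label{prop:homeo}
All the surfaces $S_\alpha$ are orientation-preservingly homeomorphic.
\end{prop}

\begin{proof}
We compare $\alpha$ with the trivial character $1$. The triple coverings $\Phi_\alpha\to\Phi$ and $\Phi_1\to\Phi$ have the same non-empty branch set $P$. Their monodromies $H_1(\Phi\setminus P)\to\mu_3$ satisfy $\rho_\alpha=\rho_1\alpha^{-1}$, where $\alpha$ factors through $H_1(\Phi)$. Let $\mu$ be a meridian of a point of $P$, so that $\rho_1(\mu)\neq1$. Pushing this point along a loop $c$ acts on $H_1(\Phi\setminus P)$ by $x\mapsto x\pm(x\cdot c)\mu$. By Poincar\'e duality on $\Phi$, a suitable $c$ gives a diffeomorphism $\phi$ of $\Phi$ with $\rho_1\circ\phi_*=\rho_\alpha$. We may take it to be the identity near $P$, and it is isotopic to the identity if $P$ is forgotten. It lifts to a diffeomorphism $\tilde\phi:\Phi_\alpha\to\Phi_1$. Put $\psi:=\mathrm{id}\times\tilde\phi:\partial W_\alpha\to\partial W_1$.

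We apply Theorem~\ref{thm:kreck} with $\cB=BSO\times B\Gamma$, using the maps $W_\alpha\to W\to B\Gamma$. The resulting maps to $\cB$ are $2$-connected by Lemma~\ref{lema:W}. Since $\phi$ is isotopic to the identity, the projections to $W$ glue, after a homotopy, to a map $W_\alpha\cup_\psi-W_1\to W$. This closed manifold has signature zero, and $H_4(W)=0$. Hence its class in $\Omega_4^{SO}(B\Gamma)=\ZZ\oplus H_4(\Gamma)$ vanishes, and $\psi$ extends to a stable diffeomorphism.

The Milnor fiber in Lemma~\ref{lema:W} is simply connected, and its intersection form is the sum of $-E_8$ and two hyperbolic planes. So condition (a) of Proposition~\ref{prop:cancel} holds with $s=2|\Gamma|+2$. We obtain a homeomorphism $\Psi:X_\alpha\to X_1$ which equals $\mathrm{id}\times\tilde\phi$ over $\DD$.

The map $\pi_1(\Phi_\alpha)\to\pi_1(X_\alpha)=\Gamma$ is onto and factors through $\pi_1(\Phi)$. Therefore $\Psi$ lifts to a homeomorphism $\Psi'$ of $X'$ which intertwines the actions of $\Gamma$ through $\Gamma_\alpha$ and $\Gamma_1$. It commutes with $f$ over $\DD$. Over $\DD'$ the covering $\beta$ is trivial. Define a homeomorphism of $\tilde S=Z\times_{\PP^1}X'$ by $(z,x)\mapsto(z',\Psi'(x))$. Here $z'=z$ over $\DD$, and over $\DD'$ we let $z'$ be the point above $f(\Psi'(x))$ on the sheet of $z$. This homeomorphism intertwines the two actions, so it descends to $S_\alpha\to S_1$.
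\end{proof}

\subsection{A smooth invariant: the canonical class modulo $3$}

We need the following consequences of Seiberg--Witten theory, see~\cite{FM,GS}. They concern minimal surfaces of general type with $b^+>1$, and their blow-ups at distinct points.
\begin{itemize}
\item[(S1)] An orientation-preserving diffeomorphism between two such minimal surfaces preserves the canonical class in $H^2(\,\cdot\,;\ZZ)$ up to sign.
\item[(S2)] An orientation-preserving self-diffeomorphism of such a blow-up permutes the exceptional classes up to sign.
\item[(S3)] None of these surfaces contains a smoothly embedded sphere of positive square.
\end{itemize}

\begin{prop}\label{prop:nondiffeo}
If $S_{\alpha_\sigma}$ and $S_{\alpha_\tau}$ are diffeomorphic, then $\tau\in\{\sigma,\bar\sigma\}$.
\end{prop}

\begin{proof}
The map $S_\alpha\to X_\alpha$ is unramified over $W_\alpha$, so the Milnor fibers lift to $S_\alpha$. Hence $b^+(S_\alpha)>1$, and $S_\alpha$ contains spheres of square $-2$. By (S3) the diffeomorphism preserves orientations, and (S1) applies.

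Consider~\eqref{eq:canonical} equivariantly. The isomorphism $K_{Y'}\cong\cO(k-\delta)$ is given by the residue form of the complete intersection $Y$, divided by $w^2$. This form is $\Gamma$-invariant, because the equations are invariant and the determinant is trivial. The group $\mu_3$ acts on it by a non-trivial character. Thus $K_{S_\alpha}$ is the tensor product of three bundles: one induced by a $\Delta$-equivariant line bundle on $\HH$, the cube of the bundle induced by $\cO(k/3)$, and the flat bundle of $\alpha^{\pm1}$.

Consequently $K_{S_\alpha}\bmod3$ lies in the subgroup $H^2(\Pi;\ZZ/3)$ of $H^2(S_\alpha;\ZZ/3)$, and its restriction to $A$ is $\pm c_1(\alpha|_A)\bmod3$. The abelianization of $A$ has exponent $3$, so the map $c_1\bmod 3:\Hom(A,\mu_3)\to H^2(A;\ZZ/3)$ is injective. Moreover $A$ is the largest finite normal subgroup of $\Pi$. So the diffeomorphism induces an automorphism $\Theta$ of $\Pi$ with
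\begin{equation}\label{eq:theta}
\Theta(A)=A,\qquad\alpha_\tau\circ\Theta=\alpha_\sigma^{\pm1}\ \text{ on }A.
\end{equation}

The minimal normal subgroups of $A$ are the Klein four-groups $V_\omega$ of its factors. Hence $\Theta(V_\omega)=V_{\theta(\omega)}$ for a permutation $\theta$ of $\Omega$, which is equivariant with respect to the automorphism of $\Delta$ induced by $\Theta$. The kernel of $\chi_\omega$ is the centralizer of $V_\omega$ in $A$, so $\chi_{\theta(\omega)}\circ\Theta=\chi_\omega^{\pm1}$. The $\chi_\omega$ form a basis of $\Hom(A,\mu_3)$, and~\eqref{eq:theta} gives $\theta(\Omega_\sigma)=\Omega_\tau$.

Every automorphism of $\Delta$ is induced by a homeomorphism of the orbifold $\HH/\Delta=\PP^1$, see~\cite{ZVC}. This homeomorphism fixes $0,1,\infty$, whose orders are distinct. So it is isotopic, relative to these points, to the identity or to complex conjugation. It follows that $E^\tau$ is isomorphic to $E^\sigma$ or to $E^{\bar\sigma}$, that is, $\tau\in\{\sigma,\bar\sigma\}$.
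\end{proof}

\subsection{Main results}

Propositions~\ref{prop:S}, \ref{prop:homeo} and~\ref{prop:nondiffeo} prove the following.

\begin{thm}\label{thm:surfaces}
For every number field $\KK$ there is a smooth, projective, geometrically connected surface $S$ over $\KK$, with ample canonical bundle, such that for all embeddings $\sigma,\tau:\KK\to\CC$:
\begin{enumerate}
\item $S^\sigma$ and $S^\tau$ are orientation-preservingly homeomorphic;
\item $S^\sigma$ and $S^\tau$ are diffeomorphic if and only if $\tau=\sigma$ or $\tau=\bar\sigma$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $g\in\Gal(\overline\QQ/\QQ)$ be different from the identity and from complex conjugation. Then there is a smooth projective surface $S$ over $\overline\QQ$ such that $S$ and $S^g$ are homeomorphic but not diffeomorphic.
\end{cor}

\begin{proof}
Apply the theorem to a number field $\KK\subset\overline\QQ$ on which $g$ differs from both the identity and complex conjugation.
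\end{proof}

\section{Embeddings and complements of curves in \texorpdfstring{$\Sigma^{(d)}$}{Sigma d}}\label{sec:curves}

\subsection{The equisingular family \texorpdfstring{$\Sigma^{(d)}$}{Sigma d}}

Let $d\geq4$ and $n=2d$. We recall the results of~\cite[\S1, Theorem~3.1 and Corollary~3.1]{ACM} that we need. The standard Cremona transformation centered at the singular points takes $\cC\in\Sigma^{(d)}$ to a smooth curve $D=\{F=0\}$ of degree $d$. In suitable coordinates,
\[
F(0,y,z)=(y+z)^d,\qquad F(x,0,z)=(x+z)^d,\qquad F(x,y,0)=(x+\zeta y)^d,
\]
with $\zeta^d=1$. Conversely, a smooth curve of degree $d$ with three non-concurrent lines, each meeting it at a single point, gives a curve in $\Sigma^{(d)}$. The connected components $\Sigma^{(d)}_\zeta=\Sigma^{(d)}_{\bar\zeta}$ correspond to the sets $\{\zeta,\bar\zeta\}$. If $\cL=\{xyz=0\}$, then
\begin{equation}\label{eq:Z3}
\pi_1(\PP^2\setminus(D\cup\cL))\cong\ZZ^3.
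\end{equation}

The complement $U=\PP^2\setminus\cC$ is obtained by blowing up the vertices of $\cL$ and removing the strict transforms of $D$ and $\cL$. It contains $\PP^2\setminus(D\cup\cL)$ as a Zariski open set. So $\pi_1(U)$ is abelian, and hence cyclic of order $n$, generated by a meridian $t$.

A regular neighborhood $N(\cC)$ is the union of three Milnor balls and a disk bundle over the remaining part $\cC^\circ$ of the curve. We write $W(\cC)$ for the closure of its complement.

\subsection{The topological type of the embedding}

We first produce the classes required in case (b) of Proposition~\ref{prop:cancel}. They come from the Seifert form of the torus knot of type $(5,6)$. Isotropic subgroups of such forms were used in~\cite{Ru,BFLL} to lower the topological four-genus.

\begin{lema}\label{lema:classes}
If $d\geq7$, there is $\cC_0\in\Sigma^{(d)}$ such that $W(\cC_0)$ satisfies condition {\rm(b)} of Proposition~\ref{prop:cancel}.
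\end{lema}

\begin{proof}
For any $\cC\in\Sigma^{(d)}$ the map $H_2(W(\cC))\to H_2(\PP^2)$ is zero, and so is the intersection form. The class $w_2$ is the reduction of the hyperplane class, which is torsion on $W(\cC)$ and hence vanishes on the universal covering.

Let $\xi=\exp(2\pi i/d)$. Let $\cC_0$ correspond to the Fermat curve $D$ with affine equation $x^d+y^d=1$ and the lines $x=\xi^5$, $x=\xi^6$, $y=\xi^6$. Put $J_p=\{1,\xi,\dots,\xi^{p-1}\}$. Since $d\geq7$, the set $([0,1]J_5)\times([0,1]J_6)$ has a contractible open neighborhood $O\subset\CC^2$ disjoint from the three lines. Let
\[
\tilde O=\{(x,y,w)\mid x^d+y^d+w^n=1,\ (x,y)\in O\}.
\]
The group $H_1(O\setminus D)$ is generated by meridians. So $\tilde O\setminus\{w=0\}$ is an open subset of the universal covering of $\PP^2\setminus\cC_0$, and $t$ multiplies $w$ by $\exp(2\pi i/n)$.

For $p\geq3$, let $L_p$ be the group with generators $a_i$, $i\in\ZZ/p$, and the relation $\sum a_i=0$. Give it the bilinear form
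\[
\theta_p\Big(\sum x_ia_i,\sum y_ia_i\Big)=\sum x_i(y_i-y_{i+1}).
\]
By Pham~\cite{Ph}, the affine surface $x^d+y^d+w^n=1$ retracts onto the join $\mu_d*\mu_d*\mu_n$, on which $x^d,y^d,w^n\geq0$. Its second homology is $L_d\otimes L_d\otimes L_n$, the $a_i$ being differences of consecutive roots of unity. The intersection form is minus the sum of $\theta_d\otimes\theta_d\otimes\theta_n$ and its transpose. The subjoin $J_5*J_6*\mu_n$ lies in $\tilde O$ and carries the sublattice $L_5\otimes L_6\otimes L_n$, on which the form is given by the same formula with $\theta_5\otimes\theta_6\otimes\theta_n$.

These classes are killed by $1+t+\dots+t^{n-1}$. So they have zero intersection with every component of $\{w=0\}\cap\tilde O$, and they lift to $\tilde O\setminus\{w=0\}$. For $\gamma\in L_5\otimes L_6$, let $\hat\gamma\in\pi_2(W(\cC_0))$ be a lift of $\gamma\otimes a_0$. With $\theta=\theta_5\otimes\theta_6$, we get
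\begin{equation}\label{eq:seifert}
\lambda(\hat\gamma,\hat\gamma')=(1-t)\big(t^{-1}\theta(\gamma',\gamma)-\theta(\gamma,\gamma')\big).
\end{equation}
Consider the elements of $L_6$ with the following coefficients on $a_1,\dots,a_6$:
\begin{align*}
g_1&=(1,1,0,-1,-1,0),& g_2&=(1,0,-1,-1,0,1),\\
g_3&=(2,1,-1,-2,-1,1),& g_4&=(1,-1,-2,-1,1,2).
\end{align*}
The numbers $g_{ij}=\theta_6(g_i,g_j)$ satisfy
\[
g_{11}=g_{22}=2,\quad g_{12}=4,\quad g_{33}=g_{44}=6,\quad g_{34}=12,\quad g_{23}=0.
\]
Hence $\gamma_1=a_1\otimes g_1+a_2\otimes g_2$ and $\gamma_2=a_3\otimes g_3+a_4\otimes g_4$ satisfy $\theta(\gamma_i,\gamma_j)=0$ for all $i,j$. Put $u_i=\hat\gamma_i$. For $\gamma=a_0\otimes g$, formula~\eqref{eq:seifert} gives
\[
\lambda(\hat\gamma,u_1)=(1-t)\,\theta_6(g,g_1),\qquad\lambda(\hat\gamma,u_2)=-(1-t)t^{-1}\theta_6(g_4,g).
\]
The pair $(\theta_6(g,g_1),\theta_6(g_4,g))$ equals $(1,0)$ for $g=a_3-a_1$, and $(0,-1)$ for $g=a_1$. Take $v_1=\hat\gamma$ in the first case and $v_2=t\hat\gamma$ in the second.
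\end{proof}

\begin{prop}\label{prop:curvehomeo}
If $d\geq7$ and $\cC_1\in\Sigma^{(d)}$, there is an orientation-preserving homeomorphism of $\PP^2$ taking $\cC_0$ to $\cC_1$.
\end{prop}

\begin{proof}
Write $N_i=N(\cC_i)$ and $W_i=W(\cC_i)$. Let $L$ be the determinant bundle on $B\Spinc$, and let $\cB$ be the circle bundle of $L^n$. A $\cB$-structure is a $\Spinc$-structure together with a nowhere zero section of $L^n$. We have $\pi_1(\cB)=\ZZ/n$ and $\pi_2(\cB)=0$. Since $n$ is even, $L^n$ is spin, and the Gysin sequence reads
\[
0=\Omega_3^{\Spinc}\longrightarrow\Omega_4(\cB)\longrightarrow\Omega_4^{\Spinc}.
\]
The last group is detected by the signature and $c_1(L)^2$, see~\cite{St}. As $c_1(L)$ is torsion on a $\cB$-manifold, $\Omega_4(\cB)$ is detected by the signature.

Let $\mathfrak s$ be the $\Spinc$-structure of $\PP^2$ with determinant $\cO(1)$. An equation $s_i$ of $\cC_i$ is a section of $\cO(n)$. The pair $(\mathfrak s,s_i)$ defines a $2$-connected map $W_i\to\cB$.

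Choose an orientation-preserving diffeomorphism $\psi:N_0\to N_1$ which takes Milnor balls to Milnor balls and is an isomorphism of disk bundles elsewhere. It exists because the two curves have the same local knots, genus and self-intersection. By coning in the balls, $\psi|_{\partial N_0}$ extends to a homeomorphism of pairs $(N_0,\cC_0)\to(N_1,\cC_1)$. Since $H^2(N_0)=\ZZ$ has no torsion, we can choose an isomorphism $\psi^*\mathfrak s\cong\mathfrak s$. Then $\psi^*s_1/s_0:\partial N_0\to\CC^*$ defines a class
\[
o(\psi)\in H^1(\partial N_0)=H^1(N_0)=H^1(\cC_0).
\]
The first equality holds because $\cC_0^2\neq0$. If $o(\psi)=0$, then $\psi$ is compatible with the $\cB$-structures on the boundaries.

We can change $o(\psi)$ in two ways. First, an automorphism of $\mathfrak s$ given by $u:N_0\to S^1$ changes it by $\pm2n[u]$. Second, represent $\eta\in H^1(\cC_0)$ by a map to $S^1$ which is equal to $1$ near the balls. Let $\rho_\eta$ rotate the fibers of the disk bundle by this map, and lift $\rho_\eta$ to $\mathfrak s$. Along $\cC_0^\circ$ the lift acts on $\cO(1)$ by some function, hence on $\cO(n)$ by its $n$-th power. Since $s_0$ vanishes transversally there, $o(\rho_\eta)\equiv\eta\bmod n$. Also $o(\psi\rho_\eta)=o(\psi)+o(\rho_\eta)$. Thus we may first arrange that $o(\psi)=n\eta$ for some $\eta$. Then $o(\psi\rho_\eta^{-n})$ is divisible by $n^2$, hence by $2n$, and it can be made zero.

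The manifolds $W_0,W_1$ have the same Euler characteristic, and both have signature zero. By Theorem~\ref{thm:kreck}, Lemma~\ref{lema:classes} and Proposition~\ref{prop:cancel}, the boundary map extends to a homeomorphism $W_0\to W_1$. We glue it to the homeomorphism $(N_0,\cC_0)\to(N_1,\cC_1)$.
\end{proof}

\subsection{A smooth invariant of the complement}

Let $d\geq6$ and $\cC\in\Sigma^{(d)}_\zeta$. Write $\zeta=\xi^h$, where $\xi=\exp(2\pi i/d)$. As in~\cite[\S2.1]{ACM}, consider the surface
\[
S_\cC=\{w^d=F(x,y,z)\}\subset\PP^3,
\]
on which $t$ now acts by $w\mapsto\xi w$. It is minimal of general type, with $b^+>1$. The preimage of each side of $\cL$ is a \emph{star} of $d$ concurrent lines. The three stars are the orbits of
\[
\ell_1=\{x=0,\ w=y+z\},\quad\ell_2=\{y=0,\ w=x+z\},\quad\ell_3=\{z=0,\ w=x+\zeta y\}.
\]
Let $\hat S$ be the blow-up of $S_\cC$ at the $3d$ points above the vertices of $\cL$, and let $\cE$ be the set of exceptional curves. It consists of the orbits of the curves $E_1,E_2,E_3$ above $\ell_1\cap\ell_2$, $\ell_2\cap\ell_3$ and $\ell_3\cap t^h\ell_1$. Let $\cD\subset\hat S$ be the strict transform of the union of $\{w=0\}$ and the $3d$ lines. Then $U_d:=\hat S\setminus\cD$ is the cyclic covering of $U$ of degree $d$.

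The rational span of the components of $\cD$ contains the $t$-invariant part of $H_2(\hat S;\QQ)$, which has rank four. In $\hat S$ each line has square $-d$, two lines of the same star meet once, and different stars are disjoint. Hence
\begin{equation}\label{eq:star}
\Big(\sum_a c_a\,t^a\ell_i\Big)^2=-(d+1)\sum_a c_a^2\qquad\text{if }\sum_a c_a=0.
\end{equation}
So the orthogonal complement $P\subset H_2(\hat S;\ZZ)$ of the components of $\cD$ is non-degenerate. It is the image of $H_2(U_d;\ZZ)$, and therefore the quotient of this group by its radical. Write $c^*$ for the orthogonal projection of a class $c$ to $P\otimes\QQ$. By unimodularity, the dual lattice $P^\vee$ consists of the projections of integral classes. Define
\[
\cN:=\{x\in P^\vee\mid x\cdot\alpha=0\text{ for every smoothly embedded sphere $\alpha\subset U_d$ with }\alpha^2=-2\}.
\]
This lattice depends only on the oriented smooth manifold $U_d$.

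\begin{lema}\label{lema:N}
The lattice $\cN$ is generated by the classes $E^*$, $E\in\cE$.
\end{lema}

\begin{proof}
Let $\alpha\subset U_d$ be a sphere of square $-2$. The reflection in $\alpha$ is induced by a diffeomorphism of $\hat S$. Suppose that $\alpha\cdot E\neq0$ for some $E\in\cE$. By (S2), $\alpha$ is then proportional to $E$ or to $E\pm E'$, with $E'\in\cE$ different from $E$. But $E$ meets two lines of $\cD$, and $E'$ meets at most one of these two, so $\alpha\notin P$. This contradiction shows that $E^*\in\cN$.

To see that the $E^*$ span $\cN\otimes\QQ$, it suffices to show that a class $\kappa\in\cN\otimes\QQ$ orthogonal to $\cE$ is zero. Such a class lies in $H^2(S_\cC;\QQ)$, is orthogonal to the $3d$ lines, and has no $t$-invariant component. Consider the family
\[
\mathcal S=\{w^d=F+s\,x^2y^2z^{d-4}\}\subset\PP^3\times\CC.
\]
All its fibers contain the $3d$ lines and are smooth along them. Also $\mathcal S\setminus\{xyz=0\}\cong(\CC^*)^2\times\CC$. So $\mathcal S$ is smooth, and the singular fibers have isolated singularities of the form $w^d=\varphi(x,y)$, away from the lines.

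We claim that the vanishing cycles are spanned by spheres of square $-2$ in $U_d$. After Morsifying $\varphi$, the function $w$ is a Lefschetz fibration on the Milnor fiber. By the Thom--Sebastiani description, the homology of the Milnor fiber is spanned by spheres of square $-2$ lying over arcs which join a critical value $w_0$ to $\xi w_0$ through $0$. Moving these arcs slightly off $0$ makes the spheres disjoint from $\{w=0\}$. They can be transported to $s=0$ in the complement of $\{w=0\}$ and the lines, since this divisor has relative normal crossings over the regular values once the centers of the stars are blown up. This proves the claim.

Thus $\kappa$ is orthogonal to all vanishing cycles, and so it is monodromy invariant. By the global invariant cycle theorem~\cite[4.1.1]{De}, it extends to a class in $H^2(\mathcal S;\QQ)$, which we may take without $t$-invariant component. Since $t$ acts trivially on the cohomology of $(\CC^*)^2\times\CC$, this class is a combination of the components of $\{xyz=0\}$. So $\kappa$ is a combination of the lines. Their span contains the hyperplane class, and is non-degenerate by the Hodge index theorem. Hence $\kappa=0$.

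It follows that every element of $\cN$ is the projection of an integral class in the rational span of $\cE$ and the components of $\cD$. The quotient of $H^2(\hat S;\ZZ)$ by the integral span of these curves embeds in the second cohomology of their complement. This group has no torsion, because by~\eqref{eq:Z3} the fundamental group of the complement is a subgroup of $\ZZ^3$. So the class is an integral combination of these curves.
\end{proof}

\begin{lema}\label{lema:zeta}
The lattice $\cN$, together with the pair of isometries $\{t,t^{-1}\}$, determines $\{\zeta,\bar\zeta\}$.
\end{lema}

\begin{proof}
For $c\in\ZZ[t]/(t^d-1)=\ZZ^d$, let $|c|$ be the Euclidean length of its projection to the hyperplane of sum zero. These projections form the dual of the root lattice $A_{d-1}$, whose shortest non-zero vectors are the images of the $\pm t^a$. Let $c=c_1E_1+c_2E_2+c_3E_3$. We obtain $c^*$ by removing from $c$ its invariant part and its projections to the three spaces in~\eqref{eq:star}. Hence
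\begin{equation}\label{eq:gram}
-(c^*)^2=\sum_i|c_i|^2-\frac{|c_1+c_2|^2+|c_2+c_3|^2+|t^hc_3+c_1|^2}{d+1}.
\end{equation}
This is at least $\frac{d-3}{d+1}\sum|c_i|^2$. It equals $\frac{d-1}{d+1}|c_i|^2$ when only one $|c_i|$ is non-zero. As $2(d-3)>d-1$, the shortest non-zero vectors of $\cN$ are exactly the $\pm t^aE_i^*$. They form three orbits under $\langle-1,t\rangle$.

Put $\langle x,y\rangle=\sum_a(x\cdot t^ay)\xi^a$. From~\eqref{eq:gram},
\[
\langle E_1^*,E_2^*\rangle\,\langle E_2^*,E_3^*\rangle\,\langle E_3^*,E_1^*\rangle=\frac{\zeta}{(d+1)^3}.
\]
This product does not depend on the representatives of the three orbits. Reordering the orbits, or inverting $t$, at most conjugates it.
\end{proof}

\begin{prop}\label{prop:curvediffeo}
Let $d\geq6$ and $\cC_i\in\Sigma^{(d)}_{\zeta_i}$, $i=1,2$. If $\PP^2\setminus\cC_1$ and $\PP^2\setminus\cC_2$ are diffeomorphic, then $\zeta_2\in\{\zeta_1,\bar\zeta_1\}$.
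\end{prop}

\begin{proof}
We first recover the meridian, following the idea of~\cite[Theorem~2.2]{ACM}. The diffeomorphism induces an isomorphism of the fundamental groups at infinity, which are those of the graph manifolds $\partial N(\cC_i)$. By Waldhausen~\cite{W67,W68}, this isomorphism is induced by a homeomorphism preserving the canonical decompositions into Seifert pieces. The pieces are three torus knot exteriors and $\cC_i^\circ\times S^1$. The last one must be preserved, and the meridian generates the center of its fundamental group. So $t$ is sent to $t^{\pm1}$, and the diffeomorphism lifts to the coverings $U_d$, conjugating $t$ to $t^{\pm1}$.

The rank of $P$ is $(d-1)(d^2-3d+3)$, which exceeds the rank $3(d-1)$ of $\cN$. Hence $U_d$ does contain spheres of square $-2$, and by (S3) the lift preserves orientations. It therefore induces an isometry of the lattices $\cN$, and Lemma~\ref{lema:zeta} applies.
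\end{proof}

\subsection{Main results on plane curves}

\begin{thm}\label{thm:curves}
Let $d\geq7$ and $\cC_i\in\Sigma^{(d)}_{\zeta_i}$, $i=1,2$.
\begin{enumerate}
\item The pairs $(\PP^2,\cC_1)$ and $(\PP^2,\cC_2)$ are orientation-preservingly homeomorphic, and both complements have fundamental group $\ZZ/2d$.
\item The complements $\PP^2\setminus\cC_1$ and $\PP^2\setminus\cC_2$ are diffeomorphic if and only if $\zeta_2\in\{\zeta_1,\bar\zeta_1\}$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Propositions~\ref{prop:curvehomeo} and~\ref{prop:curvediffeo}. Curves in the same component have diffeomorphic complements, by Ehresmann's theorem applied to a simultaneous embedded resolution.
\end{proof}

Complex conjugation preserves each of the $\lfloor d/2\rfloor+1$ components of $\Sigma^{(d)}$. So any two curves from different components answer the question of~\cite{RS}.

\begin{cor}
For $d\geq7$ there is an irreducible plane curve of degree $2d$ over the $d$-th cyclotomic field whose conjugates all have homeomorphic embeddings, while their complements are diffeomorphic only for equal or complex conjugate embeddings of the field.
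\end{cor}

\begin{proof}
Take $\zeta$ primitive, and take $F$ general over $\QQ(\zeta)$ with the prescribed restrictions to $\cL$. The conjugate of the resulting curve under $\zeta\mapsto\zeta^j$ lies in $\Sigma^{(d)}_{\zeta^j}$.
\end{proof}

\section{Open questions}\label{sec:questions}

Some bound on $d$ is needed in Theorem~\ref{thm:curves}, since the two components of $\Sigma^{(3)}$ have different fundamental groups~\cite{AC}. Lemma~\ref{lema:classes} does not reach the three intermediate cases.

\begin{question}
Which components of $\Sigma^{(d)}$ are topologically equivalent for $d=4,5,6$?
\end{question}

The invariant in Proposition~\ref{prop:nondiffeo} lies in the cohomology of the fundamental group, so it says nothing about the simply connected case.

\begin{question}
Does Theorem~\ref{thm:surfaces} hold with simply connected surfaces? Does it hold for complements of irreducible plane curves?
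\end{question}

\begin{thebibliography}{99}

\bibitem{Ab} H.~Abelson, \emph{Topologically distinct conjugate varieties with finite fundamental group}, Topology \textbf{13} (1974), 161--176.

\bibitem{AC} E.~Artal Bartolo and J.~Carmona Ruber, \emph{Zariski pairs, fundamental groups and Alexander polynomials}, J. Math. Soc. Japan \textbf{50} (1998), 521--543.

\bibitem{ACM} E.~Artal Bartolo, J.I.~Cogolludo-Agust\'in and J.~Mart\'in-Morales, \emph{Triangular curves and cyclotomic Zariski tuples}, Collect. Math. \textbf{71} (2020), 427--441. Numbering refers to the arXiv version.

\bibitem{ADK} D.~Auroux, S.K.~Donaldson and L.~Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. \textbf{326} (2003), 185--203.

\bibitem{BFLL} S.~Baader, P.~Feller, L.~Lewark and L.~Liechti, \emph{On the topological $4$-genus of torus knots}, Trans. Amer. Math. Soc. \textbf{370} (2018), 2639--2656.

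\bibitem{BCG} I.~Bauer, F.~Catanese and F.~Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. \textbf{199} (2015), 859--888.

\bibitem{Be} G.V.~Belyi, \emph{Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 267--276.

\bibitem{CS} S.E.~Cappell and J.L.~Shaneson, \emph{On four dimensional surgery and applications}, Comment. Math. Helv. \textbf{46} (1971), 500--528.

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{EV} R.W.~Easton and R.~Vakil, \emph{Absolute Galois acts faithfully on the components of the moduli space of surfaces: a Belyi-type theorem in higher dimension}, Int. Math. Res. Not. (2007), no.~20.

\bibitem{Fi} S.~Finashin, \emph{Knotting of algebraic curves in $\CC P^2$}, Topology \textbf{41} (2002), 47--55.

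\bibitem{FQ} M.H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{FMM} R.~Friedman, B.~Moishezon and J.W.~Morgan, \emph{On the $C^\infty$ invariance of the canonical classes of certain algebraic surfaces}, Bull. Amer. Math. Soc. \textbf{17} (1987), 283--286.

\bibitem{FM} R.~Friedman and J.W.~Morgan, \emph{Algebraic surfaces and Seiberg--Witten invariants}, J. Algebraic Geom. \textbf{6} (1997), 445--479.

\bibitem{GS} R.E.~Gompf and A.I.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{GJ} G.~Gonz\'alez-Diez and A.~Jaikin-Zapirain, \emph{The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces}, Proc. London Math. Soc. \textbf{111} (2015), 775--796.

\bibitem{HK} I.~Hambleton and M.~Kreck, \emph{Cancellation of hyperbolic forms and topological four-manifolds}, J. Reine Angew. Math. \textbf{443} (1993), 21--47.

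\bibitem{Ha} K.~Hayden, \emph{Corks, covers, and complex curves}, arXiv:2107.06856.

\bibitem{Kh} Q.~Khan, \emph{Cancellation for $4$-manifolds with virtually abelian fundamental group}, Topology Appl. \textbf{220} (2017), 14--30.

\bibitem{Kr} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem{Ph} F.~Pham, \emph{Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales}, Bull. Soc. Math. France \textbf{93} (1965), 333--367.

\bibitem{RS} P.~Ren and E.~Shustin, \emph{Anti-Zariski pairs}, arXiv:2606.20268.

\bibitem{Ru} L.~Rudolph, \emph{Some topologically locally-flat surfaces in the complex projective plane}, Comment. Math. Helv. \textbf{59} (1984), 592--599.

\bibitem{Se58} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium Internacional de Topolog\'ia Algebraica, Mexico, 1958, 24--53.

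\bibitem{Se64} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964), 4194--4196.

\bibitem{Sh} T.~Shirane, \emph{Connected numbers and the embedded topology of plane curves}, Canad. Math. Bull. \textbf{61} (2018), 650--658.

\bibitem{St} R.E.~Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

\bibitem{W67} F.~Waldhausen, \emph{Eine Klasse von $3$-dimensionalen Mannigfaltigkeiten II}, Invent. Math. \textbf{4} (1967), 87--117.

\bibitem{W68} F.~Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

\bibitem{Wa} C.T.C.~Wall, \emph{Diffeomorphisms of $4$-manifolds}, J. London Math. Soc. \textbf{39} (1964), 131--140.

\bibitem{ZVC} H.~Zieschang, E.~Vogt and H.-D.~Coldewey, \emph{Surfaces and planar discontinuous groups}, Lecture Notes in Math. 835, Springer, 1980.

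\end{thebibliography}

\end{document}
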